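\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cn}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}

\begin{document}

\title[Stiefel-Whitney classes and birational geometry]
{The second Stiefel-Whitney class and birational geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
T.~Saito conjectured a formula comparing the second Stiefel-Whitney
class of $\ell$-adic cohomology with the second Hasse-Witt class of
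de Rham cohomology, and established it in five cases by five different
methods. We obtain all five from one induction on the dimension, which
proves the formula for every proper smooth variety of even dimension
in characteristic $0$.
\end{abstract}

\maketitle

Serre's formula \cite{Se} expresses the Hasse-Witt invariant of a trace
form in terms of a permutation representation. In \cite{S}, Saito
proposed a generalization to proper smooth varieties of even dimension
$n$, recalled below as Conjecture \ref{cn}. His main theorem verifies it
in five cases: for certain varieties over $p$-adic fields with
$p\ne\ell$ and with $p=\ell$, for projective varieties over
${\mathbb R}$, over extensions of $\bar\Q$, and for hypersurfaces. The
first case rests on an explicit computation of the ramification of both
sides and on the determinant formula of \cite{S1}. The next three use
$p$-adic Hodge theory and \cite{S2}, polarized Hodge structures, and a
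transcendental comparison. The last needs all of these, together with
characteristic classes of symmetric complexes and the geometry of the
discriminant over $\Z$.

The purpose of this article is to replace these arguments by a single
one, which uses no property of the base field beyond its characteristic.
We show in Theorem \ref{thm} that the conjecture holds in characteristic
$0$ and for varieties that lift to characteristic $0$. This contains the
five cases.

Let $\delta(X)$ be the defect of the formula. The formula in dimension
$n-2$ implies that $\delta$ is a birational invariant in dimension $n$,
trivial on ruled varieties. It follows that $\delta$ is unramified, and
hence constant, in a suitable pencil of divisors. Thus $\delta$ respects
linear equivalence. Now $X$ is birational to a hypersurface, and a
hypersurface is linearly equivalent to a multiple of a hyperplane.
Therefore $\delta(X)$ is trivial. We never have to compute the
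ramification of either side of the formula.

Besides the standard formalism of \'etale, de Rham and coherent
cohomology, the proof uses two general theorems of birational geometry:
resolution of singularities \cite{Hi} and weak factorization
\cite{AKMW}. They are the reason why we say nothing about varieties in
positive characteristic that do not lift. No case of the conjecture is
assumed, not even Serre's formula.

The plan is borrowed from algebraic cobordism. The reduction to a
hypersurface follows the computation of the cobordism ring of a field by
Levine and Morel \cite{LM}. Proposition \ref{prdp} is a double point
relation in the sense of Levine and Pandharipande \cite{LP}, and the
modification of the pencil in Proposition \ref{prpen} is the one in their
extended double point relation. We do not need the theorems of
\cite{LM,LP} themselves. From \cite{S} we take the graded form of the
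conjecture, the use of nearby cycles and logarithmic forms, and the
elementary observations in Lemmas \ref{lmsw}.2 and \ref{lmW}, which we
prove again. Showing that a class is constant because it is unramified
is a method of Serre \cite{GMS}, also used in \cite[\S9]{S}.

Let us mention some other related work. Degenerations of quadratic
Euler characteristics are studied in \cite{LPS,Az}, and their
discriminant is compared with the determinant of cohomology in
\cite{PP}. Blow-ups and Lefschetz pencils are combined with product
formulas in \cite{S1} and, for the $\ell$-adic intersection form, in
\cite{Pa}. A Tannakian treatment of formulas of Serre's type is given
in \cite{CM}.

After preliminaries in Section \ref{scls}, we state the theorem and
introduce $\delta$ in Section \ref{scn}. Section \ref{sdeg} contains the
one degeneration formula that we need. We apply it to pencils in Section
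\ref{spen} and finish the induction in Section \ref{sbir}.

\section{Virtual representations and quadratic forms}\label{scls}

We fix a prime number $\ell$. All base fields have characteristic
$\ne2,\ell$. We write $H^i(K)=H^i(K,\Z/2\Z)$. The class of
$a\in K^\times$ in $H^1(K)$ is $\{a\}$, and $\{a,b\}$ is the cup product.
We have $\{a,a\}=\{a,-1\}$ and $\{2,-1\}=0$. Let
\[
U(K)=1+H^1(K)+H^2(K)
\]
be the abelian group given by the cup product truncated in degrees $>2$.

Let $GW(K)$ be the Grothendieck-Witt group and
$\HH=\langle1,-1\rangle$. The Hasse-Witt class is the homomorphism
$hw=1+hw_1+hw_2\colon GW(K)\to U(K)$ with $hw\langle a\rangle=1+\{a\}$.
An element of $GW(K)$ is determined by its rank and its Witt class, that
is, its class modulo $\Z\HH$. If $I$ is a totally isotropic subspace of a
non-degenerate quadratic space $M$, then $M$ and $I^\perp/I$ have the same
Witt class.

By a representation we mean a continuous finite dimensional
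$\bar\Q_\ell$-representation of the absolute Galois group $G_K$. For an
orthogonal representation $V$, we put $sw(V)=1+\det V+sw_2(V)\in U(K)$.
Here $sw_2(V)$ is the pull-back to $G_K$ of the central extension
$\widetilde O(V)\to O(V)$ by $\{\pm1\}$ defined by the Clifford algebra,
in which reflections lift to elements of order $2$. The class $sw$ is
multiplicative in orthogonal sums, and $sw_2=0$ in rank $1$; see
\cite{Fr} and \cite[Lemma 2.1]{S2}.

For a character $\psi$ of $G_K$, let $\bar c_1(\psi)\in H^2(K)$ be the
pull-back of the extension $2\colon{\mathbb G}_m\to{\mathbb G}_m$. It is
additive in $\psi$, and equals $\psi\cup\psi=\{\psi,-1\}$ if $\psi^2=1$.
We put $c_\ell=\bar c_1(\chi_\ell)$, where $\chi_\ell$ is the cyclotomic
character. Since $\Z_2^\times=\{\pm1\}\times(1+4\Z_2)$, we have
$c_2=\{-1,-1\}$. In positive characteristic $c_\ell$ comes from a finite
field and is $0$.

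\begin{lm}\label{lmsw}
In the Grothendieck group of representations of $G_K$, let $RO(K)$ be
the subgroup generated by the orthogonal ones.

{\rm 1.} The class $sw$ defines a homomorphism $RO(K)\to U(K)$.

{\rm 2.} For a virtual representation $W$, we have
$sw(W+W^\vee)=1+\bar c_1(\det W)$.
\end{lm}

\begin{proof}
1. We must show that $sw(V)$ depends only on the class of $V$. Let
$I\subset V$ be a totally isotropic subrepresentation, let
$P\subset O(V)$ be its stabilizer and let $N$ be the unipotent radical of
$P$. The identity component of the inverse image of $N$ maps
isomorphically to $N$ and is normal in the inverse image of $P$. So the
extension of $P$ comes from $P/N=GL(I)\times O(I^\perp/I)$, and
\[
sw(V)=sw(I\oplus I^\vee)\,sw(I^\perp/I).
\]
An irreducible subrepresentation is either non-degenerate or totally
isotropic. By induction on the rank, we may therefore replace $V$ by its
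semisimplification, equipped with some invariant form. Finally, two
invariant non-degenerate symmetric forms on the same representation are
related by $b'(x,y)=b(ux,y)$, with $u$ a self-adjoint equivariant
automorphism. A square root of $u$ in $\bar\Q_\ell[u]$ is an equivariant
isometry between them.

2. We may assume that $W$ is a non-zero representation. The map
$GL(W)\to SO(W\oplus W^\vee)$ is surjective on fundamental groups. Hence
the spin covering pulls back to the unique connected double covering of
$GL(W)$, which is given by the square root of the determinant.
\end{proof}

We will use two classical facts \cite[Part 1, \S\S7, 9]{GMS}. First, let
$K$ be a complete discrete valuation field with residue field $k$ and
uniformizer $t$. Then $H^i(k)$ injects in $H^i(K)$, and every element of
$H^i(K)$ is uniquely of the form
\begin{equation}\label{eqres}
\alpha+\{t\}\cup\rho,\qquad \alpha\in H^i(k),\quad\rho\in H^{i-1}(k).
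\end{equation}
We call $\rho$ the residue, and we say that the elements of
$U(k)\subset U(K)$ are unramified. Second, by Faddeev's theorem, an
element of $U(k(t))$ that is unramified at every closed point of
${\mathbb A}^1_k$ belongs to $U(k)$.

\section{Saito's conjecture}\label{scn}

A variety will mean a proper smooth scheme of pure dimension over a
field, possibly disconnected or empty. For a variety $X$ over $K$, we put
\[
H^q_\ell(X)=H^q(X_{\bar K},\bar\Q_\ell),\qquad
b_q=\dim H^q_\ell(X),\qquad b_{dR,q}=\dim H^q_{dR}(X/K),
\]
\[
\chi^p(X)=(-1)^p\chi(X,\Omega^p_{X/K}),\qquad
\chi(X)=\sum_p\chi^p(X)=\sum_q(-1)^qb_{dR,q}.
\]

Suppose that $X$ has even dimension $n=2m$. The cup product and the
trace, for which a rational point has degree $1$, make $H^n_\ell(X)(m)$
an orthogonal representation and $H^n_{dR}(X)$ a quadratic space. We put
$d_X=hw_1(H^n_{dR}(X))$ and
\[
r=\sum_{q<n}(-1)^qb_{dR,q},\qquad
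\beta=\frac12\sum_{q<n}(-1)^q(n-q)b_q,
\]
\[
\eta(X)=\sum_{p<m}(m-p)\chi^p(X).
\]
As in \cite[\S2]{S}, let $e_q=\det H^q_\ell(X)\cdot\chi_\ell^{qb_q/2}$, a
character of order at most $2$, and let $e=\sum_{q<n}e_q\in H^1(K)$. The
invariants $e$ and $\beta$ serve only to state the conjecture in its
original form.

\begin{cn}[{\cite[Conjecture 2.3]{S}}]\label{cn}
For a variety $X$ of dimension $n=2m$ over $K$, we have in $H^2(K)$
\begin{align*}
&sw_2(H^n_\ell(X)(m))+\{e,-1\}+\beta c_\ell\\
&\quad=hw_2(H^n_{dR}(X))+\{2,d_X\}+\eta(X)(c_\ell-c_2)\\
&\qquad+
\begin{cases}
r\{d_X,-1\}+\binom r2\{-1,-1\}&\text{if $m$ is even},\\[2pt]
(r+b_{dR,n}-1)\{d_X,-1\}+\binom{r+b_{dR,n}}2\{-1,-1\}
&\text{if $m$ is odd}.
\end{cases}
\end{align*}
\end{cn}

\begin{thm}\label{thm}
Conjecture {\rm\ref{cn}} holds under either of the following conditions.

{\rm 1.} The characteristic of $K$ is $0$.

{\rm 2.} $X$ is the closed fiber of a proper smooth scheme over a complete
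discrete valuation ring of characteristic $0$ with residue field $K$.
\end{thm}

\begin{cor}[{Saito \cite[Theorem 2.5]{S}}]\label{corS}
Conjecture {\rm\ref{cn}} holds in each of the following cases.

{\rm 1.} $K$ is finite over $\Q_p$ with $p\ne2,\ell$, and $X$ has a
projective regular flat model whose closed fiber is smooth except for
ordinary double points.

{\rm 2.} $K$ is finite over $\Q_\ell$ with $\ell>n+1$, and $X$ has a proper
smooth model.

{\rm 3.} $X$ is projective over $K={\mathbb R}$.

{\rm 4.} $K$ contains $\bar\Q$.

{\rm 5.} $X\subset\PP^{n+1}_K$ is a smooth hypersurface and $\ell>n+1$.
\end{cor}

\begin{proof}
Theorem \ref{thm}.1 covers everything except the case 5 in positive
characteristic. There, lift the equation of $X$ to a Cohen ring of $K$.
The resulting hypersurface is proper and flat with smooth closed fiber.
Hence it is smooth and Theorem \ref{thm}.2 applies.
\end{proof}

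We now put the conjecture in an additive form. Define
\begin{align*}
v(X)&=\sum_q(-1)^q[H^q_\ell(X)(m)],\\
\gamma(X)&=\langle(-1)^m\rangle\, H^n_{dR}(X)+r\HH .
\end{align*}
By Poincar\'e duality, $v(X)$ lies in $RO(K)$ and $\gamma(X)\in GW(K)$ has
rank $\chi(X)$. We put
\[
T(X)=(v(X),\gamma(X),\eta(X))\in RO(K)\oplus GW(K)\oplus\Z
\]
and define the {\em defect} $\delta(X)\in U(K)$ as the image of $T(X)$ by
the homomorphism
\begin{equation}\label{eqdelta}
(v,\gamma,\eta)\mapsto
sw(v)\,hw(\gamma)^{-1}\bigl(1+\{2,hw_1(\gamma)\}+\eta(c_\ell-c_2)\bigr).
\end{equation}
It is multiplicative in disjoint unions and commutes with extension of
the base field.

\begin{lm}\label{lmeq}
If $\delta(X)=1$, then Conjecture {\rm\ref{cn}} holds for $X$.
\end{lm}

\begin{proof}
Since $\{2,-1\}=0$, the assumption gives
\[
sw_2(v(X))=hw_2(\gamma(X))+\{2,d_X\}+\eta(X)(c_\ell-c_2).
\]
We have $v(X)=[H^n_\ell(X)(m)]+W+W^\vee$ with
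$W=\sum_{q<n}(-1)^q[H^q_\ell(X)(m)]$, and $\det W=e\cdot\chi_\ell^\beta$.
By Lemma \ref{lmsw}, $sw_2(v(X))$ is the left hand side of the conjecture.

Put $M=H^n_{dR}(X)$. If $m$ is even, then
$hw(\gamma(X))=hw(M)(1+\{-1\})^r$. If $m$ is odd, then
$\gamma(X)=(r+b_{dR,n})\HH-M$, so that
\[
hw(\gamma(X))=
\bigl(1+d_X+\{d_X,-1\}+hw_2(M)\bigr)(1+\{-1\})^{r+b_{dR,n}}.
\]
The terms of degree $2$ give the right hand side.
\end{proof}

\begin{lm}\label{lmbl}
Assume that $K$ has characteristic $0$ and that $n=2m\ge2$.

{\rm 1.} For a variety $Z$ of dimension $n-1$, we have
$\delta(Z\times\PP^1)=1$.

{\rm 2.} Let $X'$ be the blow-up of an $n$-dimensional variety $X$ along a
smooth closed subscheme $Z$ of pure codimension $\nu\ge2$. Then
\[
T(X')=T(X)+T(Z\times\PP^{\nu-2}).
\]
\end{lm}

\begin{proof}
1. Put $W=\sum_q(-1)^q[H^q_\ell(Z)(m)]$. The K\"unneth formula gives, in
any characteristic,
\begin{equation}\label{eqP1}
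\begin{gathered}
v(Z\times\PP^1)=W+W(-1),\qquad \gamma(Z\times\PP^1)=\chi(Z)\HH,\\
\chi^p(Z\times\PP^1)=\chi^p(Z)+\chi^{p-1}(Z).
\end{gathered}
\end{equation}
By Serre duality, $\chi(Z)=2N$ with $N=\sum_{p<m}\chi^p(Z)$. Poincar\'e
duality on $H^*_\ell(Z)(m)$ takes values in $\bar\Q_\ell(1)$ and is
alternating in the middle degree. Hence $W(-1)=W^\vee$ and
$\det W=\chi_\ell^N$. For $Z\times\PP^1$ we thus have
\[
sw(v)=1+Nc_\ell,\qquad hw(\gamma)=(1+\{-1\})^{2N}=1+Nc_2,
\]
and $\eta=\sum_{p<m}(2m-2p-1)\chi^p(Z)\equiv N\bmod2$. The three factors
in (\ref{eqdelta}) cancel.

2. Put $Z'=Z\times\PP^{\nu-2}$, of dimension $n-2$. In $\ell$-adic, de
Rham and Hodge cohomology, the blow-up formula reads
\[
H^*(X')=H^*(X)\oplus H^{*-2}(Z')(-1).
\]
This proves the equality for $v$, for $\eta$ and for the rank of $\gamma$.

Let $j\colon E\to X'$ be the exceptional divisor and
$\xi=c_1(\cO(-E)|_E)$. The orthogonal complement of $H^n_{dR}(X)$ in
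$H^n_{dR}(X')$ is the direct sum $M$ of the spaces
$M_i=j_*(\xi^iH^{n-2-2i}_{dR}(Z))$ for $0\le i\le\nu-2$. The pairing of
$j_*(\xi^iz)$ and $j_*(\xi^{i'}z')$ is
\[
-{\rm Tr}_E(\xi^{i+i'+1}zz')=
\begin{cases}
0&\text{if }i+i'<\nu-2,\\
-{\rm Tr}_Z(zz')&\text{if }i+i'=\nu-2.
\end{cases}
\]
So $\bigoplus_{2i<\nu-2}M_i$ is totally isotropic, with orthogonal
$\bigoplus_{2i\le\nu-2}M_i$ in $M$. The Witt class of $M$ is therefore $0$
for odd $\nu$ and is that of $\langle-1\rangle H^{n-\nu}_{dR}(Z)$ for even
$\nu$. In both cases it is the class of
$\langle-1\rangle H^{n-2}_{dR}(Z')$. Multiplying by
$\langle(-1)^m\rangle$ gives the class of $\gamma(Z')$.
\end{proof}

\section{Degenerations}\label{sdeg}

Let $R$ be a complete discrete valuation ring with uniformizer $t$,
fraction field $K$ and residue field $k$ of characteristic $\ne2,\ell$.
We have the inflation $RO(k)\to RO(K)$ and the map $GW(k)=GW(R)\to GW(K)$.
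Through (\ref{eqdelta}), they are compatible with the inclusion
$U(k)\subset U(K)$.

\begin{lm}\label{lmW}
Let $n=2m$.

{\rm 1.} For a variety $X$ of dimension $n$, the Witt class of
$H^n_{dR}(X)$ is that of Serre duality on $H^m(X,\Omega^m_X)$, up to a sign
depending only on $n$.

{\rm 2.} Let $\cX$ be a regular proper flat scheme of relative dimension
$n$ over $R$, with closed fiber $X_0$. Let $\cE$ be a vector bundle on
$\cX$ with a perfect $(-1)^m$-symmetric pairing to the dualizing sheaf
$\omega_{\cX/R}$. Then the Witt class of $H^m(\cX_K,\cE)$ is the image of
that of $H^m(X_0,\cE|_{X_0})$.
\end{lm}

\begin{proof}
1. The Hodge to de Rham spectral sequence is multiplicative, and
$E_1^{n,n}=H^{2n}_{dR}(X)$. By induction from Serre duality, each page is
self-dual and its differential is self-adjoint up to sign. Hence
$E_{s+1}^{m,m}=I^\perp/I$, where $I\subset E_s^{m,m}$ is the image of
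$d_s$. Likewise $E_\infty^{m,m}=I^\perp/I$ for $I=F^{m+1}H^n_{dR}(X)$.

2. Put $M=H^m(\cX,\cE)$ and $N=H^{m+1}(\cX,\cE)$. We have an exact sequence
\[
0\to M/tM\to H^m(X_0,\cE|_{X_0})\to N[t]\to0.
\]
The subspace $I=M_{\rm tors}\otimes k$ of $M/tM$ is orthogonal to $M/tM$.
By Grothendieck duality \cite{Ha}, $N_{\rm tors}$ is dual to
$M_{\rm tors}$, so $\dim I=\dim N[t]$. Therefore $I^\perp=M/tM$. It
follows that $M/M_{\rm tors}$ is a self-dual lattice in $H^m(\cX_K,\cE)$
with reduction $I^\perp/I$.
\end{proof}

\begin{pr}\label{prdp}
Let $\cX$ be a regular proper flat scheme of relative dimension $n=2m$
over $R$. Assume that the closed fiber is a sum $X_0=A+B$ of smooth
divisors meeting transversally along a smooth scheme $D$. Then $T(\cX_K)$
is the image of $T(A)+T(B)-T(D\times\PP^1)$. Consequently,
\[
\delta(\cX_K)=\delta(A)\,\delta(B)\,\delta(D\times\PP^1)^{-1}
\quad\text{in }U(k)\subset U(K).
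\]
\end{pr}

We allow $B$ to be empty. In that case $\cX$ is smooth and the formula
reads $\delta(\cX_K)=\delta(X_0)$.

\begin{proof}
Near a point of $D$, the scheme $\cX$ is \'etale over
$R[x_0,\dots,x_n]/(x_0x_1-t)$. Elsewhere it is smooth over $R$.

We begin with $v$. The sheaves of nearby cycles are
$R^0\Psi=\bar\Q_\ell$ and $R^1\Psi=\bar\Q_\ell(-1)_D$, and the others
vanish \cite[\S3]{Il}. Write $[\ \ ]$ for the alternating sum of the
$\ell$-adic cohomology groups. The spectral sequence of nearby cycles and
the Mayer-Vietoris sequence give
\[
[\cX_K]=[X_0]-[D](-1)=[A]+[B]-[D]-[D](-1).
\]
By (\ref{eqP1}), this is the assertion for $v$.

Next we treat $\eta$ and the rank of $\gamma$. Let
$\Omega^1_{\cX/R}(\log)$ be the bundle of relative logarithmic forms.
Near $D$ it has the basis $\theta,dx_2,\dots,dx_n$, where
$\theta=dx_1/x_1=-dx_0/x_0$. Its determinant is $\omega_{\cX/R}$, since the
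two agree outside $D$, which has codimension $2$. Inside the sheaf of
rational $p$-forms on $X_0$, consider
\[
\cE^p=\Omega^p_{\cX/R}(\log)|_{X_0},\qquad
\cE'^p=\Omega^p_A\oplus\Omega^p_B,
\]
and put $\cF^p=\cE^p\cap\cE'^p$ and $\cG^p=\cE^p+\cE'^p$. All four agree
outside $D$. To describe them near $D$, put
\[
\cJ=\cO_A(-D)\oplus\cO_B(-D)\ \subset\ \cO=\cO_{X_0}\ \subset\
\widetilde\cO=\cO_A\oplus\cO_B.
\]
A $p$-form is uniquely a sum
$\sum f_I\,dx_I+\sum g_{I'}\,\theta\wedge dx_{I'}$ with
$I,I'\subset\{2,\dots,n\}$. Let $(P,Q)$ denote the sheaf of forms with all
$f_I\in P$ and all $g_{I'}\in Q$. Then
\begin{equation}\label{eqloc}
\cE^p=(\cO,\cO),\quad \cE'^p=(\widetilde\cO,\cJ),\quad
\cF^p=(\cO,\cJ),\quad \cG^p=(\widetilde\cO,\cO).
\end{equation}
Hence the residue on $A$ along $D$ gives
$\cE^p/\cF^p\simeq\Omega_D^{p-1}$, and the difference of the two
restrictions to $D$ gives $\cE'^p/\cF^p\simeq\Omega^p_D$. Since
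$\chi(\cX_K,\Omega^p)=\chi(X_0,\cE^p)$, we obtain
\[
\chi^p(\cX_K)=\chi^p(A)+\chi^p(B)-\chi^p(D)-\chi^{p-1}(D).
\]
By (\ref{eqP1}), this proves the assertion for $\eta$ and for the rank of
$\gamma$.

It remains to compare the Witt classes. That of $\gamma(D\times\PP^1)$ is
$0$. By Lemma \ref{lmW}, it is enough to show that $H^m(X_0,\cE^m)$ and
\[
H^m(X_0,\cE'^m)=H^m(A,\Omega^m_A)\oplus H^m(B,\Omega^m_B)
\]
have the same Witt class. Their forms $b$ and $b'$ are both induced by the
wedge product into $\cE^n=\omega_{X_0}$ and by the trace of $X_0$, because
this trace restricts to those of $A$ and $B$. The sheaves $\cJ$ and
$\widetilde\cO$ are exchanged by $R{\mathcal H}om(-,\cO)$, by duality for
the finite map $A\amalg B\to X_0$. By (\ref{eqloc}), the wedge product
therefore identifies $\cG^m$ with $R{\mathcal H}om(\cF^m,\omega_{X_0})$.
Consider the exact sequence
\[
0\to\cF^m\to\cE^m\oplus\cE'^m\to\cG^m\to0
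\]
given by the diagonal and the difference. With Serre duality on $X_0$, it
yields an exact sequence
\[
H^m(\cF^m)\to H^m(\cE^m)\oplus H^m(\cE'^m)\to H^m(\cF^m)^\vee,
\]
in which the second map is the transpose of the first for the form
$b\oplus-b'$. Thus the image of the first map is its own orthogonal, and
$b\oplus-b'$ has Witt class $0$.
\end{proof}

\section{Pencils}\label{spen}

In this section, all fields have characteristic $0$. We first treat
dimension $0$, where the argument is that of \cite[Part 1]{GMS} restricted
to a line.

\begin{lm}[Serre \cite{Se}]\label{lm0}
For a variety $X$ of dimension $0$ over $k$, we have $\delta(X)=1$.
\end{lm}

\begin{proof}
Write $X={\rm Spec}\,k[x]/(f)$ with $f$ monic and separable of degree $d$.
The case $d\le1$ is clear. If $d=2$, we may take $f=x^2-a$. Then
$sw(v)=1+\{a\}$ and $hw(\gamma)=hw\langle2,2a\rangle=1+\{a\}+\{2,a\}$, so
$\delta(X)=1$.

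In general, the monic polynomials of degree $d$ with at most $d-2$
distinct roots form a set of dimension $d-2$. The lines joining them to
$f$ cover a set of dimension at most $d-1$. So there is a monic $g$ with
$d$ distinct roots in $k$ such that $f_t=(1-t)f+tg$ has at least $d-1$
distinct roots for every $t\in\bar k$. At each closed point of
${\mathbb A}^1_k$, Hensel's lemma writes $f_t$ as the product of a
polynomial of degree $\le2$ and a polynomial with separable reduction.
The defect of the first factor is trivial and that of the second is
unramified. By Faddeev's theorem, the defect of $k(t)[x]/(f_t)$ lies in
$U(k)$. Its values at $t=0$ and $t=1$ are $\delta(X)$ and $1$.
\end{proof}

For the rest of this section, we fix an even integer $n\ge2$ and assume:
\begin{itemize}
\item[$(*)$] Every variety of dimension $n-2$ over every field of
characteristic $0$ has trivial defect.
\end{itemize}
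We call a variety ruled if it is birational to $Z\times\PP^1$ for some $Z$.
By resolution of singularities, $Z$ can be taken proper and smooth.

\begin{lm}\label{lmbir}
In dimension $n$, the defect is a birational invariant and is trivial on
ruled varieties.
\end{lm}

\begin{proof}
The weak factorization theorem \cite[Theorem 0.3.1]{AKMW} states that two
birational proper smooth varieties over a field of characteristic $0$ are
connected by a chain of blow-ups and blow-downs with smooth centers. By
Lemma \ref{lmbl}.2 and $(*)$, these do not change $\delta$. The second
assertion now follows from Lemma \ref{lmbl}.1.
\end{proof}

\begin{lm}\label{lmodp}
Let $\cX$ be a regular proper flat scheme of relative dimension $n$ over
$k[[t]]$ whose closed fiber $X_0$ is smooth except for ordinary double
points. Then $\delta(\cX_{k((t))})$ is unramified.
\end{lm}

\begin{proof}
For $i=1,2$, write the component of degree $i$ of the defect as
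$\alpha_i+\{t\}\cup\rho_i$, following (\ref{eqres}). Let $\Sigma$ be the
reduced singular locus of $X_0$. The blow-up $A$ of $X_0$ along $\Sigma$ is
smooth, and its exceptional divisor $D$ is a smooth quadric of dimension
$n-1\ge1$ over $\Sigma$. The Weil restriction of $D$ from $\Sigma$ to $k$ is
geometrically a product of such quadrics, so it is geometrically
integral. Let $k_1$ be its function field. Then $H^j(k)\to H^j(k_1)$ is
injective for $j\le1$, and $D\to\Sigma$ has a section over $k_1$.

Put $k'=k_1(u)$, where $u$ is an indeterminate, and make the base change
\[
k[[t]]\to k'[[s]],\qquad t\mapsto us^2 .
\]
At a point of $\Sigma$, the function $t$ is a non-degenerate quadratic
form $q(x_0,\dots,x_n)$ in local parameters of $\cX$, plus terms of higher
order. After the base change, the total space has an ordinary double
point with tangent cone $q(x)=us^2$. Blowing up $\Sigma_{k'}$ gives a
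regular scheme with closed fiber $A_{k'}+Q$. Here $Q$ is the smooth
projective quadric $q(x)=us^2$ over $\Sigma_{k'}$, and it meets $A_{k'}$
transversally along its hyperplane section $D_{k'}$.

Since $Q\to\Sigma_{k'}$ has a section, $Q$ is birational to
$\PP^n_{\Sigma_{k'}}$ and is ruled. By Proposition \ref{prdp} and Lemma
\ref{lmbir}, the defect of $\cX_{k'((s))}$ is $\delta(A_{k'})$. As
$\{t\}=\{u\}$ over $k'((s))$, this means that
$\alpha_i+\{u\}\cup\rho_i\in H^i(k_1(u))$ is the image of the component of
degree $i$ of $\delta(A)\in U(k)$. Taking the residue at $u=0$, we find
that $\rho_i$ vanishes over $k_1$, and hence over $k$.
\end{proof}

\begin{pr}\label{prpen}
Let $Y$ be a projective variety of dimension $n+1$ over $k$. Let $A$ and
$B$ be smooth divisors meeting transversally, with $B$ possibly empty,
such that $L=\cO(A+B)$ is very ample. Then
\[
\delta(C)=\delta(A)\,\delta(B)
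\]
for every $k$-rational member $C$ of some dense open subset of $|L|$.
\end{pr}

\begin{proof}
Let $a,b,c$ be sections defining $A,B,C$, and put
$Y^\circ=Y\setminus(A\cup B)$. For general $c$, the divisor $C$ is smooth
and $A+B+C$ has simple normal crossings. Moreover, the function $c/ab$ on
$Y^\circ$ has only non-degenerate critical points. Indeed, since $L$ is
very ample, the pairs $(y,c)$ with $d(c/ab)_y=0$ form a subbundle of corank
$n+1$ in $Y^\circ\times\Gamma(Y,L)$. This is a smooth scheme of the same
dimension as $\Gamma(Y,L)$, so it is \'etale over a dense open subset of
$\Gamma(Y,L)$. Its fiber at $c$ is the critical scheme of $c/ab$.

For such a $c$, let $\cX\subset Y\times\PP^1$ be the pencil $ab=tc$ and let
$\delta\in U(k(t))$ be the defect of its generic fiber. Over
$\PP^1\setminus\{0\}$, the map $\cX\to\PP^1$ is smooth at the points above
$A\cup B$, by transversality. Above $Y^\circ$ it is given by the function
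$t^{-1}=c/ab$. Hence Lemma \ref{lmodp} shows that $\delta$ is unramified at
every closed point other than $0$. The fiber at $\infty$ is $C$, so the
value of $\delta$ there is $\delta(C)$ by Proposition \ref{prdp}.

Along the fiber $A+B$ at $t=0$, the scheme $\cX$ is regular outside
$A\cap B\cap C$. We blow up the ideal $(a,t)$, which is invertible outside
this locus. Near a point of $A\cap B\cap C$, regard $a,b,c$ as part of a
system of coordinates on $Y$. The two charts of the blow-up are
\[
a=ta',\quad c=a'b\qquad\text{and}\qquad t=at',\quad b=t'c .
\]
They are smooth over $k$, with $a',b,t$ and $a,t',c$ respectively among
their coordinates. So the new total space is regular along the fiber at
$0$. This fiber is a transversal sum $A'+B$, where $A'$ is the blow-up of
$A$ along $A\cap B\cap C$. By Proposition \ref{prdp} and Lemma \ref{lmbir},
$\delta$ is unramified at $0$ with value $\delta(A)\delta(B)$.

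By Faddeev's theorem $\delta$ lies in $U(k)$, and its values at $0$ and
$\infty$ agree.
\end{proof}

\begin{cor}\label{corlin}
Let $Y$ be as above. Let $(A_i)$ and $(A'_j)$ be finite families of smooth
divisors on $Y$, with repetitions allowed. If $\sum A_i$ and $\sum A'_j$ are
linearly equivalent, then $\prod\delta(A_i)=\prod\delta(A'_j)$.
\end{cor}

\begin{proof}
By Proposition \ref{prpen} with $B$ empty, all smooth members of a very
ample system $|L|$ have the same defect, say $\varphi(L)$. Let $A$ be a
smooth divisor such that $L(A)$ is also very ample. Choosing a smooth
$B\in|L|$ transversal to $A$, we get $\varphi(L(A))=\delta(A)\varphi(L)$.
Now take $L$ so ample that its twists by all partial sums of the $A_i$ and
of the $A'_j$ are very ample. Then both products are equal to
$\varphi(L(\sum A_i))\,\varphi(L)^{-1}$.
\end{proof}

\section{Birational argument}\label{sbir}

\begin{proof}[Proof of Theorem {\rm\ref{thm}}]
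By Lemma \ref{lmeq}, it suffices to show that $\delta(X)=1$.

1. We use induction on the even integer $n$, for all fields of
characteristic $0$ at once. The case $n=0$ is Lemma \ref{lm0}. Let $n\ge2$
and assume $(*)$. We may suppose that $X$ is connected. By the primitive
element theorem, $X$ is birational to an integral hypersurface
$S\subset\PP^{n+1}_K$, possibly singular, of some degree $d$.

By Hironaka's theorem \cite{Hi}, there is a composition
$\pi\colon Y\to\PP^{n+1}_K$ of blow-ups with smooth centers of codimension
$\ge2$ such that
\[
\pi^*S=S'+\sum_im_iE_i,
\]
where the strict transform $S'$ and the exceptional prime divisors $E_i$
are smooth. The variety $S'$ is birational to $X$. Each $E_i$ is ruled,
being birational to a projective bundle with fibers of positive
dimension. By Bertini's theorem, the pull-back $P$ of a general hyperplane
is smooth. It is birational to $\PP^n$, and so it is ruled as well. Since
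$\pi^*S$ is linearly equivalent to $dP$, Lemma \ref{lmbir} and Corollary
\ref{corlin} give
\[
\delta(X)=\delta(S')\prod_i\delta(E_i)^{m_i}=\delta(P)^d=1 .
\]

2. Let $F$ be the fraction field of the valuation ring. By Proposition
\ref{prdp} with $B$ empty, the injection $U(K)\to U(F)$ sends $\delta(X)$
to the defect of the generic fiber. This is trivial by 1.
\end{proof}

\end{document}
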